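\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\hb}{\hbar}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\tV}{\tilde V}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{The Exact Semiclassical Spectrum of a Potential Well}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the eigenvalues of a semiclassical Schr\"odinger operator,
known exactly for all small $\hbar$, determine a potential well. In one
dimension we prove that they do, with no hypothesis of symmetry, asymmetry
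or analyticity. In every dimension $n\ge3$ we prove that they do not: there
are non-congruent, strictly convex, real analytic wells on convex domains,
with any prescribed distinct frequencies, whose spectra coincide for every
$\hbar$. In particular a nonresonant quantum Birkhoff canonical form need
not determine the Taylor series of the potential.
\end{abstract}

\maketitle

\section{Introduction}

Let
\begin{equation}
S_\hb=-\frac{\hb^2}{2}\Delta+V(x),
\end{equation}
where $V\ge0$ is a smooth function on $\RR^n$ and $V^{-1}([0,a])$ is compact.
The part of the spectrum lying in $[0,a)$ is discrete. We call two such
potentials \emph{isospectral below $a$} if these eigenvalues agree, with
multiplicities, for all sufficiently small $\hb$. We call them
\emph{congruent} if they differ by a Euclidean isometry. Our subject is
whether isospectral wells must be congruent.

In one dimension, Colin de Verdi\`ere \cite{Col} and Guillemin and Wang
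\cite{GW} recover a well from the first two terms of the expansion of
$\operatorname{trace}f(S_\hb)$. These terms give the two slopes of the well
at each height, but they do not say which slope belongs to which side. Both
papers therefore impose an asymmetry condition, and both show that without
it there are non-congruent wells whose spectra agree modulo
$O(\hb^\infty)$; in \cite{GW} there are uncountably many. Colin de
Verdi\`ere asked whether the exact spectra of his examples differ. Guillemin
and Hezari \cite{GH} and West \cite{Wes} proved this for certain pairs
obtained by adding two bumps to the harmonic oscillator.

We settle the question for all wells. Say that $V\in C^\infty(\RR)$ is a
\emph{single well below $a$} if $\min V<a$, the set $\{V<E\}$ is connected
for every $E\le a$, and $V'\ne0$ almost everywhere on $\{V<a\}$. The minimum
may be infinitely degenerate, and the two sides may have contact of infinite
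order at infinitely many heights.

\begin{theoremA}
Let $n=1$ and let $V$ be a single well below $a$. Let $\tV\ge0$ be any smooth
potential with $\tV^{-1}([0,a])$ compact. If $V$ and $\tV$ are isospectral
below $a$, then, after a substitution $x\mapsto c\pm x$ in $\tV$, the sets
$\{V<a\}$ and $\{\tV<a\}$ coincide and $V=\tV$ on them.
\end{theoremA}

As in \cite{GH} and \cite{Wes}, the missing information is carried by
tunnelling. The difficulty is that the tunnelling effect is exponentially
small, whereas the unknown lower part of the well could disturb the
eigenvalues by much more. In \S2 we introduce a way of comparing such effects
for complex $\hb$. In \S3 we use Brownian loops to control the lower part of
the well, and in \S4 we prove Theorem A.

In higher dimensions the potential is known to be determined if it is radial
and monotone \cite{DHV}. Its Taylor series at a nondegenerate minimum is
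determined if the frequencies (the square roots of the eigenvalues of the
Hessian) are rationally independent and $V$ has enough symmetry
\cite{GU}, \cite{Hez}. For recent results in the plane with one reflection
symmetry see \cite{Wan} and \cite{Wei}. Colin de Verdi\`ere and Guillemin
\cite{CG} asked whether the Taylor series is determined in every dimension
without symmetry, and expected a negative answer. In \S5 we confirm this for
$n\ge3$, in a stronger form.

\begin{theoremB}
Let $n\ge3$ and $0<\omega_1<\dots<\omega_n$. There are $\lceil n/2\rceil!$
real analytic, strictly convex functions $V_\sigma$ on convex open sets
$\Omega_\sigma\subset\RR^n$, tending to $+\infty$ at the boundary and at
infinity, such that
\begin{enumerate}
\item $V_\sigma(x)=\frac12\sum\omega_i^2x_i^2+O(|x|^3)$ at the origin;
\item no two of their $3$-jets at the origin are related by an element of
$O(n)$;
\item for every $\hb>0$, the Friedrichs extensions of
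$-\frac{\hb^2}2\Delta+V_\sigma$ on $\Omega_\sigma$ all have the same
eigenvalues, with multiplicities.
\end{enumerate}
\end{theoremB}

For example, in cylindrical coordinates on $\RR^3$, the potentials
\begin{equation}\label{example}
\frac{r^2}{8}+\frac{6}{r^2\cos^2(2\sqrt3\,\theta)}+z^2
\qquad\text{and}\qquad
\frac{r^2}{4}+\frac{3}{r^2\cos^2(\sqrt6\,\theta)}+\frac{z^2}{2},
\end{equation}
each taken on the wedge around $\theta=0$ where it is finite, are isospectral
for every $\hb$. Their frequencies are $1,\sqrt2,\sqrt3$.

Finally, in \S6 we construct non-congruent smooth potentials with several
wells which are isospectral for every $\hb$. They show that Theorem A fails
if the connectedness hypothesis is dropped.

\section{Weyl Functions and Their Rates of Decay}

In \S\S2--4 we have $n=1$. We put $k=\sqrt2/\hb$, so that the equation
$S_\hb y=Ey$ becomes
\begin{equation}\label{ode}
y''=k^2(V-E)y,
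\end{equation}
and we allow $k$ to be complex. For a function $f$ defined far out on the ray
$\arg k=\theta$, set
\[
H_f(\theta)=\limsup_{r\to\infty}\frac1r\log|f(re^{i\theta})|.
\]
Let $\cA$ be the algebra of functions that are holomorphic on some half plane
$\re k\ge k_0>0$, are real on the real axis, and satisfy there
\[
|f(k)|\le C|k|^Ne^{-\ell\re k}
\]
for some $C$, $N$ and real $\ell$. The supremum of these $\ell$ is the
\emph{rate} $\tau(f)$. By the Phragm\'en--Lindel\"of theorem the supremum is
finite and attained unless $f=0$, and
\begin{equation}\label{ind}
H_f(\theta)=-\tau(f)\cos\theta,\qquad |\theta|<\pi/2 .
\end{equation}
In particular the rate can be computed on the real axis. Let $\cB$ be the
algebra of functions $f$ such that $k\mapsto f(ik)$ is in $\cA$, with the
corresponding notion of rate. For $f\in\cB$ one has
$H_f(\theta)=-\tau(f)\sin\theta$ for $0<\theta<\pi$.

We will use the following standard bound. If $w\ge0$ is smooth on a compact
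interval and has only simple zeros, the transfer matrix $T(k)$ of
$y''=k^2wy$ across the interval satisfies
\begin{equation}\label{transfer}
\|T(k)^{\pm1}\|\le C|k|^N\exp\Big(|\re k|\int\sqrt w\,dx\Big),\qquad |k|\ge1 .
\end{equation}
(Apply Gronwall's inequality to $y'\pm k(w+|k|^{-2})^{1/2}y$.)

Now let $0<L\le\infty$. Let $w$ be positive on $(0,L)$ and smooth up to the
finite endpoints, and if $L=\infty$ let $w$ be bounded away from zero near
infinity. For $\re k>0$ the form $k^{-1}\int(|y'|^2+k^2w|y|^2)$ is coercive.
Hence $y''=k^2wy$ has a unique solution of finite energy with $y(0)=1$ and,
if $L<\infty$, $y(L)=0$. It depends holomorphically on $k$. Its \emph{Weyl
function} is
\begin{equation}\label{energy}
M(k)=-y'(0)=\int_0^L\big(|y'|^2+k^2w|y|^2\big)\,dx .
\end{equation}
Put $A(x)=\int_0^x\sqrt w$.

\begin{lemma}\label{weyl}
\emph{(a)} For finite $x\in[0,L]$, the functions $y(x)$ and $y'(x)$ are
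bounded by a power of $|k|+1/\re k$ for $|k|\ge1$. They belong to $\cA$ and
have rate at least $A(x)$.

\emph{(b)} Let $\tilde w$ be another such weight on $(0,\tilde L)$, equal to
$w$ on $[0,d]$, where $0<d<\min(L,\tilde L)$. Then
$\tau(M-\tilde M)\ge2A(d)$. Equality holds if $w$ and $\tilde w$ agree on no
longer initial interval.
\end{lemma}

\begin{proof}
By \eqref{energy}, $M/k$ has positive real part on the right half plane, so
it is bounded by a power of $|k|+1/\re k$. Its real part controls
$\int|y'|^2$, and the bounds on $y(x)$ and $y'(x)$ follow. For real
$k\to\infty$ the WKB approximation gives
\begin{equation}\label{wkb}
y(x)=e^{-kA(x)+o(k)}\quad(x<L),\qquad |y'(x)|\le e^{-kA(x)+o(k)}\quad(x\le L).
\end{equation}
This proves (a).

Let $M_d$ and $\tilde M_d$ be the Weyl functions of the restrictions of the
weights to $(d,L)$ and $(d,\tilde L)$. The Wronskian of $y$ and $\tilde y$ is
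constant on $[0,d]$, so
\[
M-\tilde M=y(d)\tilde y(d)(M_d-\tilde M_d).
\]
By \eqref{wkb}, $\tau(M-\tilde M)=2A(d)+\tau(M_d-\tilde M_d)\ge2A(d)$.

Suppose that $\tau(M_d-\tilde M_d)>0$. By the inequality just proved, this
remains true if both intervals are shortened to $(d,d+\varepsilon)$. The
Liouville substitution $\xi=\int_d^x\sqrt w$, $z=w^{1/4}y$ turns the equation
into $z_{\xi\xi}=(k^2+q)z$, where $q=w^{-1/4}(w^{1/4})_{\xi\xi}$. Since $w$
and $\tilde w$ have the same jet at $d$, the Weyl functions of $q$ and
$\tilde q$ differ by $O(e^{-ck})$ as $k\to+\infty$, for some $c>0$. Simon's
local Borg--Marchenko theorem \cite{Sim} says that in this situation
$q=\tilde q$ on some interval $[0,\delta]$. Then $w^{1/4}$ and
$\tilde w^{1/4}$, as functions of $\xi$, solve the same linear equation with
the same Cauchy data. Since $dx=w^{-1/2}d\xi$, the weights agree on an
interval to the right of $d$.
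\end{proof}

Next let $V$ be a single well below $a$, let $E\in(\min V,a)$ be a regular
value, and write $K=\{V\le E\}=[x_2,x_1]$. Let $\partial_1=d/dx$ and
$\partial_2=-d/dx$ be the outward derivatives at the two ends. Let $\psi_i$
be the solution of \eqref{ode} that has finite energy on the half line beyond
$x_i$, and let $\varphi_i$ be the solution that vanishes at the other end of
$K$. Normalize both to equal $1$ at $x_i$, and set
\[
m_i=-\partial_i\psi_i(x_i),\qquad n_i=\partial_i\varphi_i(x_i).
\]
Let $b$ be the value at $x_1$ of the solution with Cauchy data $(0,1)$ at
$x_2$.

Lemma \ref{weyl} applies outside $K$ with $w=V-E$. It applies inside $K$ with
$w=E-V$ and with $-ik$ in place of $k$. Thus $m_i\in\cA$ and $n_i\in\cB$ have
nonnegative rates, and $1/b=\varphi_1'(x_2)\in\cB$ has positive rate. By
\eqref{transfer}, $b\in\cB$ as well. The transfer matrix across $K$ has
determinant one, diagonal entries $bn_2$ and $bn_1$, and upper right entry
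$b$. So the Wronskian $F=\psi_1\psi_2'-\psi_1'\psi_2$, which is holomorphic
for $\re k>0$, is given by
\begin{equation}\label{F}
F=b\,\big[(m_1+n_1)(m_2+n_2)-b^{-2}\big].
\end{equation}

The next lemma is the main tool. It says that a linear expression in $n_i$
with coefficients in $\cA$ admits no exponential cancellation along any ray
in the first quadrant.

\begin{lemma}\label{nocancel}
Let $g_0,g_1\in\cA$ and $\tau=\min(\tau(g_0),\tau(g_1))$. Then
\[
H_{g_0+g_1n_i}(\theta)\ge-\tau\cos\theta,\qquad 0<\theta<\pi/2 .
\]
\end{lemma}

\begin{proof}
We may assume that $\tau$ is finite and, after multiplying by $e^{\tau k}$,
that $\tau=0$. Suppose that $H_{g_0+g_1n_i}(\theta)\le-\delta<0$. Choose
$x_0$ in the interior of $K$ so close to $x_i$ that
\[
S=\Big|\int_{x_0}^{x_i}\sqrt{E-V}\,dx\Big|<\delta .
\]
Let $\chi$ be the solution of \eqref{ode} with Cauchy data $(1,0)$ or $(0,1)$
at $x_0$, and put
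\[
f=g_0\chi(x_i)+g_1\partial_i\chi(x_i).
\]
This function is holomorphic and of exponential type on a right half plane,
and it is real on the real axis. On the ray $\arg k=\theta$,
\[
f=(g_0+g_1n_i)\chi(x_i)+g_1(\varphi_i\,\partial_i\chi-\chi\,\partial_i\varphi_i).
\]
By \eqref{transfer} the first term has $H(\theta)\le-\delta+S\sin\theta<0$.
The Wronskian in the second term, evaluated at $x_0$, is $\pm\varphi_i(x_0)$
or $\pm\varphi_i'(x_0)$. By Lemma \ref{weyl} this term has
$H(\theta)\le-S\sin\theta<0$.

Hence $H_f(-\theta)=H_f(\theta)<0$. The sector $|\arg k|\le\theta$ has
opening less than $\pi$, so the Phragm\'en--Lindel\"of theorem gives
$H_f(0)<0$. This holds for both choices of $\chi$. For real $k$ the transfer
matrix from $x_0$ to $x_i$ has a polynomially bounded inverse, again by
\eqref{transfer}. Therefore $g_0$ and $g_1$ both decay exponentially on the
real axis, contrary to $\tau=0$.
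\end{proof}

\section{Spectral Information Beyond All Orders}

Throughout this section $V$ and $\tV$ are single wells that are isospectral
below $a$. We suppose given levels $\min V<s_1<s_0<E<a$, with $E$ a regular
value, such that
\begin{equation}\label{band}
\{V\le s\}=\{\tV\le s\}=:K_s\qquad\text{for }s_1\le s\le E .
\end{equation}
Thus $V=\tV$ on $K_E\setminus K_{s_1}$, but the two potentials need not agree
anywhere else. A tilde marks the objects of \S2 formed with $\tV$. By Lemma
\ref{weyl}, $\tilde n_i-n_i\in\cB$ has positive rate.

\begin{proposition}\label{det}
The function $\tilde b/b-1\in\cB$ has positive rate.
\end{proposition}

\begin{proof}
Put $K'=K_{s_0}$. For $t>0$ consider the measure on loops
$\gamma:[0,t]\to\RR$ obtained by integrating over $x$ the Wiener measure on
paths from $x$ to $x$. We use the generator $d^2/dx^2$, so that the latter
measure has mass $(4\pi t)^{-1/2}$. The loops meeting $K'$ have finite total
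mass. For each $\delta>0$, those among them of diameter at least $\delta$
have mass at most $Ce^{-c/t}$.

Let $\sigma_t$ be the distribution of the mean value
$t^{-1}\int_0^tV(\gamma)$ over the loops that meet $K'$. Let $\rho_t$ be its
distribution over the loops that stay in $K'$.

\emph{Step 1: $\sigma_t=\tilde\sigma_t$ on $[0,s_0)$.}
Fix $t$, and let $N(\lambda)$ be the eigenvalue counting function of
$-d^2/dx^2+\mu V$ on $\RR$. Let $\xi_L$ be the counting function of the same
operator on $[-L,L]$ minus the counting function on $[-L,L]\setminus K'$,
both with Dirichlet conditions. By the Feynman--Kac formula,
\[
\int e^{-t\mu s}\,d\sigma_t(s)
=\lim_{L\to\infty}t\int_0^\infty e^{-t\lambda}\xi_L(\lambda)\,d\lambda .
\]
Dirichlet decoupling at the two ends of $K'$ gives
$0\le\xi_L(\lambda)\le2+|K'|\sqrt\lambda$. The exterior problem has no
eigenvalues below $\mu s_0$, so $\xi_L\to N$ almost everywhere on
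$[0,\mu s_0)$. Therefore, as $\mu\to\infty$,
\[
\int e^{-t\mu s}\,d\sigma_t(s)
=t\int_0^{\mu s_0}e^{-t\lambda}N(\lambda)\,d\lambda
+O\big(\sqrt\mu\,e^{-t\mu s_0}\big).
\]
For large $\mu$ the integral on the right is the same for $V$ and $\tV$. So
the Laplace transform of the finite measure $\sigma_t-\tilde\sigma_t$ has
rate at least $s_0$. By the Paley--Wiener theorem this measure is supported
in $[s_0,\infty)$.

\emph{Step 2: the total variation of $\rho_t-\tilde\rho_t$ is at most
$Ce^{-c/t}$.}
Choose $s'\in(s_1,s_0)$. A loop that leaves $K'$ and has mean value at most
$s'$ must also meet $K_{s'}$, so its diameter is bounded below. Hence on
$[0,s']$ the measures $\sigma_t-\rho_t$ and $\tilde\sigma_t-\tilde\rho_t$
have mass $O(e^{-c/t})$. Step 1 now gives the assertion on $[0,s']$.

On $(s',s_0]$ we argue directly. The loops in $K'$ that miss $K_{s_1}$
contribute equally to $\rho_t$ and $\tilde\rho_t$. A loop that meets
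$K_{s_1}$, and on which $V$ or $\tV$ has mean value greater than $s'$, must
leave $K_{s'}$. Its diameter is again bounded below.

\emph{Step 3.}
Let $k=i\kappa$ with $\kappa>0$. Denote by $b'$ and $n_i'$ the analogues of
$b$ and $n_i$ for the equation \eqref{ode} on the smaller interval $K'$. If
$\lambda_j$ are the Dirichlet eigenvalues of $-d^2/dx^2+\kappa^2(E-V)$ on
$K'$, the product formula for $b'$ reads
$b'=|K'|\prod_j\lambda_j(\pi j/|K'|)^{-2}$. Hence
\[
\log\frac{\tilde b'}{b'}
=\int_0^\infty\sum_j\big(e^{-t\lambda_j}-e^{-t\tilde\lambda_j}\big)\frac{dt}{t}
=\int_0^\infty\!\!\int e^{-t\kappa^2(E-s)}\,d(\rho_t-\tilde\rho_t)(s)\,\frac{dt}t .
\]
By Step 2 the right hand side is bounded by
\[
C\int_0^\infty e^{-c/t-t\kappa^2(E-s_0)}\,\frac{dt}{t}=O(e^{-c'\kappa}).
\]
The computation that gave \eqref{F} also gives
\[
b=b_1b_2\,b'\,\big[(M_1+n_1')(M_2+n_2')-(b')^{-2}\big],
\]
where $b_i$ and $M_i$ are the analogue of $b$ and the Weyl function for the
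$i$-th component of $K_E\setminus K'$. These are the same for $V$ and $\tV$.
The numbers $M_i$ and $n_i'$ are positive and bounded away from zero, by
\eqref{energy}. By Lemma \ref{weyl}, $\tilde n_i'-n_i'$, $1/b'$ and
$1/\tilde b'$ are exponentially small. So $\tilde b/b-1$ decays exponentially
on the imaginary axis.
\end{proof}

\begin{proposition}\label{ratio}
The quotient $u=F/\tilde F$ belongs to $\cA$, and $\tau(u)\ge0$. Moreover
$(m_2+n_2)^{-1}$ is polynomially bounded on each ray $0<\arg k<\pi/2$.
\end{proposition}

\begin{proof}
Let $k$ lie in the open first quadrant. Since $\psi_2(x_1)=b(m_2+n_2)$, we
have $F=bPQ$ with
\[
P=m_2+n_2,\qquad Q=m_1+\psi_2'(x_1)/\psi_2(x_1).
\]
Integration by parts expresses each of $P$ and $Q$ as
$\int(|y'|^2+k^2(V-E)|y|^2)\,dx$ for a nonconstant function $y$. So $-P/k^2$
and $-Q/k^2$, as functions of $k^2$, map the upper half plane into itself. In
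particular $F$ has no zeros off the real axis. It also follows that for
$\re k\ge1$ the functions $P^{\pm1}$ and $Q^{\pm1}$ are bounded by a power of
$|k|+1/\im k$. This proves the last assertion.

The same bound holds for $b/\tilde b$. For $\im k\ge1$ this follows from
Proposition \ref{det} with $V$ and $\tV$ interchanged. For $\im k\le1$ it
follows from \eqref{transfer} and Lemma \ref{weyl}(a). Using conjugation for
the lower quadrant, we get
\begin{equation}\label{ubound}
|u(k)|\le C\big(|k|+1/|\im k|\big)^N,\qquad \re k\ge1 .
\end{equation}

A real number $k>0$ is a zero of $F$ exactly when $E$ is an eigenvalue of
$S_\hb$, where $\hb=\sqrt2/k$. Such a zero is simple. Indeed, if $y$ is the
real eigenfunction, $dF/d(k^2)$ is a nonzero multiple of
\[
\int(V-E)y^2\,dx=-k^{-2}\int(y')^2\,dx\ne0 .
\]
By isospectrality, $F$ and $\tilde F$ have the same large real zeros. Hence
$u$ is holomorphic on a right half plane. The sub-mean value inequality for
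$\log|u|$ on unit discs now removes the term $1/|\im k|$ from \eqref{ubound}.
\end{proof}

\section{Inverse Spectral Result: Recovering an Arbitrary Potential Well}

We now prove Theorem A. By \cite[\S\S3--4]{GW} the spectrum determines, for
$\lambda<a$, the integrals of $1$ and of $(V')^2$ over
$\{\xi^2/2+V\le\lambda\}$. By Abel inversion it therefore determines the
push-forward measures
\begin{equation}\label{push}
V_*(dx)\qquad\text{and}\qquad V_*\big((V')^2dx\big)
\end{equation}
on $[0,a)$. In particular $V$ and $\tV$ have the same minimum value, which we
take to be $0$. Let $R\subset(0,a)$ be the set of their common regular
values. It is open and of full measure.

We first check that $\tV$ is a single well. Let $E\in R$, and let $S_j$ be
the integrals of $\sqrt{E-\tV}$ over the components of $\{\tV<E\}$. By
\eqref{push} their sum $S$ is the corresponding integral for $V$. By the
Bohr--Sommerfeld rule the number of eigenvalues below $E$ is
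\[
N(k)=\sum_j\Big\lfloor\frac{kS_j}{\pi}+\frac12+o(1)\Big\rfloor .
\]
So the asymptotic mean of $(N(k)-kS/\pi)e^{-i\omega k}$, as $k\to\infty$,
vanishes for $0<\omega<2\min S_j$ and does not vanish for
$\omega=2\min S_j$. Applying the same reasoning to $V$ gives $\min S_j=S$.
Thus $\{\tV<E\}$ is connected for $E\in R$, and hence for all $E\le a$.
Finally $\tV_*(dx)$ is absolutely continuous, so by Sard's theorem
$\tV'\ne0$ almost everywhere on $\{\tV<a\}$.

Put both minima at the origin. Define $f_1,f_2\ge0$ by
$V(f_1(s))=V(-f_2(s))=s$, and let $p_i=f_i'$. The functions $f_i$ and
$\tilde f_i$ are absolutely continuous. On $R$ the measures \eqref{push} have
the continuous densities $p_1+p_2$ and $1/p_1+1/p_2$, so
\[
\{\tilde p_1(s),\tilde p_2(s)\}=\{p_1(s),p_2(s)\},\qquad s\in R .
\]
This is the information used in \cite{Col} and \cite{GW}. It splits the set
$\{s\in R:p_1\ne p_2\}$ into two open subsets,
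\[
\Sigma_+=\{\tilde p_1=p_1\ne p_2\},\qquad \Sigma_-=\{\tilde p_1=p_2\ne p_1\}.
\]
If one of these is empty, the theorem follows. Suppose that neither is.

Reflecting $\tV$ interchanges the two sets. So we may assume that some
interval $[s_1,s_0]\subset\Sigma_+$ lies below a point of $\Sigma_-$. Put
\[
s_*=\inf\big(\Sigma_-\cap(s_0,a)\big)>s_0 .
\]
Then $\tilde p_i=p_i$ almost everywhere on $[s_1,s_*]$, and the intervals
$\{V\le s_1\}$ and $\{\tV\le s_1\}$ have equal length. After a translation
of $\tV$, therefore, $\{V\le s\}=\{\tV\le s\}$ for $s_1\le s\le s_*$. By the
definition of $s_*$, the potentials differ at points just outside each of the
two ends of $\{V\le s_*\}$, arbitrarily close to them.

For $s_0<E<s_*$ consider the tunnelling distances from the turning points to
these two ends,
\[
A_i(E)=\int_E^{s_*}p_i(s)\sqrt{s-E}\,ds .
\]
Since $p_1\ne p_2$ just above $s_0$, Abel inversion shows that the continuous
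function $A_1-A_2$ is not identically zero on $(s_0,s_*)$. Fix
$E\in R\cap(s_0,s_*)$ where it does not vanish. Reflecting both potentials if
necessary, we may assume that $A_1<A_2$ at $E$. Condition \eqref{band} holds,
and by Lemma \ref{weyl}(b),
\begin{equation}\label{rates}
\tau(\tilde m_1-m_1)=2A_1<2A_2=\tau(\tilde m_2-m_2).
\end{equation}

By \eqref{F}, the equation $F=u\tilde F$ reads
\begin{equation}\label{main}
(m_1+n_1)(m_2+n_2)-b^{-2}
=u\,\frac{\tilde b}{b}\,
\big[(\tilde m_1+\tilde n_1)(\tilde m_2+\tilde n_2)-\tilde b^{-2}\big].
\end{equation}
By Lemma \ref{weyl} and Proposition \ref{det}, the functions
\[
b^{-2},\qquad \tilde b^{-2},\qquad \tilde n_i-n_i,\qquad \tilde b/b-1
\]
belong to $\cB$ and have rates at least $c$, for some $c>0$. By Lemma
\ref{weyl} and Proposition \ref{ratio}, all the factors in \eqref{main} are
polynomially bounded on rays in the open first quadrant, and so is
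$(m_2+n_2)^{-1}$. In \eqref{main} we drop $b^{-2}$ and $\tilde b^{-2}$,
replace $\tilde b/b$, $\tilde n_i$, $\tilde m_2$ by $1$, $n_i$, $m_2$, and
divide by $m_2+n_2$. With
\[
g_0=u\tilde m_1-m_1\in\cA,\qquad g_1=u-1\in\cA,
\]
the result is
\[
H_{g_0+g_1n_1}(\theta)\le\max(-c\sin\theta,\,-2A_2\cos\theta),
\qquad 0<\theta<\pi/2 .
\]
However small $c$ may be, the maximum equals $-2A_2\cos\theta$ when $\theta$
is close to $\pi/2$. By Lemma \ref{nocancel}, both $g_0$ and $g_1$ then have
rate at least $2A_2$. Hence so does
\[
\tilde m_1-m_1=g_0-g_1\tilde m_1 .
\]
This contradicts \eqref{rates} and proves Theorem A. \qed

\begin{remark}
Suppose that $V$ and $\tV$ tend to $+\infty$ at infinity and that $V$ is a
single well below every level above its minimum. Each eigenvalue is an
analytic function of $\hb>0$ and tends to the minimum of the potential as
$\hb\to0$. So isospectrality below one level $a>\min V$ implies equality of
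the whole spectra for all $\hb$, and $V$ and $\tV$ are congruent on all of
$\RR$. In particular the exact spectrum separates all the non-congruent wells
in the families of \cite{Col} and \cite{GW}.
\end{remark}

\section{Isospectral Analytic Wells in Higher Dimensions}

Theorem B rests on a planar well whose spectrum is that of a harmonic
oscillator plus a term that does not involve the frequency of this
oscillator. The hidden oscillator can then be exchanged with a visible one.

By a \emph{profile} we mean a function $w$, real analytic on
$[-\pi/2,\pi/2]$, positive inside and zero at the ends, such that
\[
w(0)=1,\qquad w'(0)=0,\qquad w''(0)=-1,\qquad w+4w''\le0 .
\]
Examples are $w=\cos t+\varepsilon t^3g(t)\cos^3t$, with $g$ any analytic
function and $\varepsilon$ small. Let $e_0(\hb)<e_1(\hb)<\cdots$ be the
eigenvalues of the Friedrichs extension of
$-\frac{\hb^2}{2}\frac{d^2}{dt^2}+\frac1{2w^2}$. For $0<\alpha\le\beta$ put
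$m=2\beta/\alpha\ge2$, and define on the sector $|\theta|<\pi/(2m)$
\begin{equation}\label{U}
U_{\alpha,\beta}=\frac{\alpha^2r^2}{8}+\frac{m^2}{2r^2w(m\theta)^2}-\beta .
\end{equation}
For $w=\cos t$ this is one of the potentials of Tremblay, Turbiner and
Winternitz \cite{TTW}, who computed its spectrum.

\begin{lemma}\label{sector}
The function $U_{\alpha,\beta}$ has positive definite Hessian and tends to
$+\infty$ at the boundary of the sector and at infinity. In Cartesian
coordinates $(x,y)$ centered at its minimum,
\[
U_{\alpha,\beta}=\tfrac12(\alpha^2x^2+\beta^2y^2)+\text{higher order terms},
\]
and the coefficient of $xy^2$ is not zero. The eigenvalues of the Friedrichs
extension of $-\frac{\hb^2}2\Delta+U_{\alpha,\beta}$ are
\begin{equation}\label{Uspec}
\hb\alpha\big(l+\tfrac12\big)+\beta\big(\sqrt{2e_j(\hb)}-1\big),\qquad l,j\ge0 .
\end{equation}
\end{lemma}

\begin{proof}
The Hessian of $\phi=rw(m\theta)$ has eigenvalues $0$ and
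$(w+m^2w'')/r\le0$. So $\phi$ is positive and concave, and $\phi^{-2}$ is
convex. Since $\phi$ tends to zero at the boundary, the first assertion
follows. With $X=r\cos\theta$ and $y=r\sin\theta$,
\[
U_{\alpha,\beta}=\frac{\alpha^2(X^2+y^2)}8+\frac{m^2}{2X^2}
+\frac{m^2(m^2-1)y^2}{2X^4}-\beta+O(y^3).
\]
The critical point is $(X_0,0)$, where $X_0^2=2m/\alpha$. There the value is
$0$, the Hessian is $\operatorname{diag}(\alpha^2,\beta^2)$, and
$\partial_X\partial_y^2U_{\alpha,\beta}=-4m^2(m^2-1)X_0^{-5}\ne0$.

In the variable $t=m\theta$ one sees that the angular operator has
eigenvalues $m^2e_j$. Expansion in its eigenfunctions reduces the problem to
the Friedrichs extensions, on $L^2(r\,dr)$, of
\[
\frac{\hb^2}2\Big(-\partial_r^2-\frac1r\partial_r+\frac{\nu^2}{r^2}\Big)
+\frac{\alpha^2r^2}8,\qquad \nu=\frac{m\sqrt{2e_j}}{\hb}.
\]
The eigenfunctions are Laguerre functions, and the eigenvalues are
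$\frac12\hb\alpha(2l+1+\nu)$. Since $\alpha m/2=\beta$, we obtain
\eqref{Uspec}.
\end{proof}

Now let $q=\lfloor n/2\rfloor$ and $p=n-q$. There are $p!$ injective maps
$\sigma:\{1,\dots,q\}\to\{1,\dots,p\}$. For each of them define, using the
centered coordinates of the lemma,
\begin{equation}
V_\sigma(x)=\sum_{j=1}^qU_{\omega_{\sigma(j)},\,\omega_{p+j}}
\big(x_{\sigma(j)},x_{p+j}\big)
+\sum_{i\le p,\ i\notin\operatorname{image}\sigma}\tfrac12\omega_i^2x_i^2 .
\end{equation}
Its domain $\Omega_\sigma$ is a product of convex sectors and lines. By the
lemma, $V_\sigma$ is analytic and strictly convex, tends to $+\infty$ at the
boundary and at infinity, and satisfies (1). By \eqref{Uspec} its eigenvalues
are
\[
\hb\sum_{i=1}^p\omega_i\big(l_i+\tfrac12\big)
+\sum_{i=p+1}^n\omega_i\big(\sqrt{2e_{l_i}(\hb)}-1\big),
\qquad l_1,\dots,l_n\ge0 .
\]
They do not depend on $\sigma$, which proves (3).

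Since the $\omega_i$ are distinct, an orthogonal map preserving the quadratic
part can only change the signs of the coordinates. For $i\le p$, the monomial
$x_ix_{p+j}^2$ occurs in $V_\sigma$ if and only if $i=\sigma(j)$. So the
$O(n)$-orbit of the $3$-jet determines $\sigma$. This proves (2) and
completes the proof of Theorem B. \qed

\medskip
Up to a translation and an additive constant, \eqref{example} is the case
$w=\cos t$, $\omega=(1,\sqrt2,\sqrt3)$. Regrouping the factors of a product
is also the source of Urakawa's isospectral domains \cite{Ura}, where the
factors come from reflection groups.

\begin{remark}
Fix $a>0$, and let $W_\sigma$ be any smooth function on $\RR^n$ that equals
$V_\sigma$ on $\{V_\sigma\le a\}$ and exceeds $a$ elsewhere. By Agmon
estimates \cite{HS}, its eigenvalues below any $a'<a$ are within
$O(e^{-c/\hb})$ of the Dirichlet eigenvalues of $V_\sigma$ on
$\{V_\sigma<a\}$. The same is true of $V_\sigma$ itself, as one sees by
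choosing one such function with $W_\sigma\le V_\sigma$ and using the min-max
principle. So the $W_\sigma$ are smooth potentials on $\RR^n$, analytic and
strictly convex below $a$, whose spectra below $a'$ agree up to exponentially
small errors. For rationally independent frequencies the low-lying spectrum
determines the quantum Birkhoff canonical form \cite{GPU}. Hence the
$V_\sigma$ have the same canonical form, although their Taylor series are
inequivalent.
\end{remark}

\begin{remark}
The examples depend on the arbitrary profile $w$. The rescaled potentials
$\varepsilon^{-2}V_\sigma(\varepsilon x)$ are still isospectral, and they
converge to $\frac12\sum\omega_i^2x_i^2$ uniformly on compact subsets of
$\mathbb C^n$ as $\varepsilon\to0$. Thus uniqueness fails arbitrarily near
every harmonic oscillator with distinct frequencies. If $n=3$ and $w$ is
even, each $V_\sigma$ is even in two of the three variables. So evenness in
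all the variables, the hypothesis of \cite{GU}, cannot be weakened to
evenness in all but one.
\end{remark}

\section{Isospectral Potentials with Several Wells}

The following construction combines the homometric sets of crystallography
\cite{Pat} with a matrix identity of the kind studied by Horowitz \cite{Hor}.

For $\rho\in C_0^\infty(\RR)$, $c\in\RR$ and $\zeta\ne0$, consider the
equation $y''=(\zeta^2+c\rho)y$. Let $T_\rho$ be the matrix, in the basis
$e^{\zeta x},e^{-\zeta x}$, that carries a solution from the left of the
support of $\rho$ to the right. It has determinant one. Translating $\rho$
conjugates $T_\rho$ by a diagonal matrix. Reflecting $\rho$ replaces $T_\rho$
by $JT_\rho^{-1}J$, where $J$ interchanges the basis vectors. Neither
operation changes the diagonal entries.

Let $\rho_0\ge0$ be even and supported in $[-1,1]$, with maximum value $1$
attained only at the origin. For $\epsilon\in\{\pm1\}^N$ define
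\begin{equation}\label{comb}
\rho_j(x)=\sum_{d\in\{0,1,3\}}\rho_{j-1}\big(x-\epsilon_j10^jd\big),
\qquad 1\le j\le N,
\end{equation}
and put $\rho^\epsilon=\rho_N$. We claim that the diagonal of
$T_{\rho^\epsilon}$ does not depend on $\epsilon$.

The three terms in \eqref{comb} are supported in disjoint intervals. So
$T_{\rho_j}$ is a product of three diagonal conjugates of
$T=T_{\rho_{j-1}}$. Its diagonal entries involve $T_{12}$ and $T_{21}$ only
through $T_{12}T_{21}=T_{11}T_{22}-1$. Hence, for fixed $\epsilon_j$, they
depend only on the diagonal of $T$, and they are unchanged when $\rho_{j-1}$
is reflected. But reflecting $\rho_{j-1}$, applying \eqref{comb} and
reflecting the result amounts to changing the sign of $\epsilon_j$. The claim
follows by induction.

Translate $\rho^\epsilon$ so that its leftmost maximum is at the origin. Its
maxima are then the numbers $\sum10^jd_j$, where $d_j\in\{0,1,3\}$ if
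$\epsilon_j=1$ and $d_j\in\{0,2,3\}$ if $\epsilon_j=-1$. So $\rho^\epsilon$
and $\rho^{\epsilon'}$ are congruent only if $\epsilon'=\pm\epsilon$.

Now take $V=1-\rho^\epsilon$ and $c=-2/\hb^2$. The essential spectrum is
$[1,\infty)$. The eigenvalues are the numbers $1-\hb^2\zeta^2/2$ with
$\zeta>0$ and $(T_{\rho^\epsilon})_{11}=0$, and they are simple. For $n>1$ we
add $\frac12(x_2^2+\dots+x_n^2)$. We have proved

\begin{theorem}
For every $n\ge1$ and $N\ge2$ there are $2^{N-1}$ pairwise non-congruent
potentials $0\le V\in C^\infty(\RR^n)$, with $V^{-1}([0,a])$ compact and
nonempty for all $0<a<1$, that have the same spectrum for every $\hb>0$,
including the multiplicities of the eigenvalues in $[0,1)$.
\end{theorem}

\begin{remark}
The same functions give confining examples in the punctured plane. For large
$L$ regard $G_\epsilon(\theta)=1+\rho^\epsilon(L\theta)$ as a function on the
circle. The Hill discriminant of
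$-\frac{\hb^2}2\partial_\theta^2+G_\epsilon$ is
$e^{2\pi L\zeta}(T_{\rho^\epsilon})_{11}+e^{-2\pi L\zeta}(T_{\rho^\epsilon})_{22}$,
for the appropriate $c$ and $\zeta$. So its periodic eigenvalues do not
depend on $\epsilon$. Separating variables as in Lemma \ref{sector}, we see
that the potentials $r^2/2+G_\epsilon(\theta)/r^2$ are isospectral for every
$\hb$. They are congruent only if $\epsilon'=\pm\epsilon$.
\end{remark}

\begin{remark}
None of our exactly isospectral examples is both smooth on all of $\RR^n$ and
confining. Whether such examples exist, a point raised in \cite{GH}, is not
decided here. Theorem A excludes them among single wells on the line. We also
leave open the analogue of Theorem B for $n=2$.
\end{remark}

\end{document}
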